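\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Fil}{Fil}
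\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Genus two curves with good reduction in an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By analogy with Ih's conjectures, one expects that only finitely many curves of genus two over $\overline{\bQ}$ have good reduction outside a given finite set of primes and Jacobian isogenous to a given abelian surface $A$. When $A$ has no nontrivial endomorphisms, we prove this for isogenies whose degree is supported on any fixed finite set of primes. For arbitrary isogenies, we show that the minimal degree has a bounded number of prime factors, and that the curves of minimal degree at most $X$ form $O(\log^*X)$ Galois orbits. The proof combines sharp height bounds for Humbert surfaces with a gap principle that is uniform in the place.
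\end{abstract}

\maketitle

\section{Introduction}

\subsection{A Shafarevich problem over $\overline{\bQ}$}
By Faltings' theorem, a number field carries only finitely many curves of genus two with good reduction outside a finite set $S$ of primes. Over $\overline{\bQ}$ this is false. For example, the curve $y^2=x(x-1)(x-\zeta)(x-\zeta^2)(x-\zeta^3)$ has good reduction outside $2$ whenever the order of the root of unity $\zeta$ is a product of two distinct primes greater than $3$. Habegger and Pazuki \cite{HP} asked whether finiteness returns for curves whose Jacobian has complex multiplication. We consider the same question for curves whose Jacobian lies in a given isogeny class.

Let $A$ be an abelian surface over a number field $K$. Write $\cC(A,S)$ for the set of isomorphism classes of curves of genus two over $\overline K$ that have good reduction at every place not above $S$ and whose Jacobian is isogenous to $A$. For such a curve $C$, let $d(C)$ be the least degree of an isogeny $A\to\Jac(C)$. Let $\log^*X$ be the number of times that $\log$ must be applied to $X$ to reach a number at most $1$.

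\begin{mainthm}\label{main}
Suppose that $\End(A_{\overline K})=\bZ$, and let $S$ be a finite set of primes.
\begin{enumerate}
\item The number of prime factors of $d(C)$, counted with multiplicity, is bounded on $\cC(A,S)$. In particular, for every finite set $\Sigma$ of primes, only finitely many $C\in\cC(A,S)$ admit an isogeny $A\to\Jac(C)$ whose degree is supported on $\Sigma$.
\item For $X\geq2$, the curves $C\in\cC(A,S)$ with $d(C)\leq X$ form $O(\log^*X)$ orbits under $\Gal(\overline K/K)$.
\end{enumerate}
\end{mainthm}

Part (1) settles the question for $\Sigma$-isogeny classes of such surfaces. For the full isogeny class, part (2) falls short of finiteness. Remark \ref{remains} identifies the estimate that is missing.

A curve whose Jacobian has good reduction has bad reduction exactly when the Jacobian reduces to a product of elliptic curves with the product polarization. These products form the Humbert surface $H_1$. Behind Theorem \ref{main} is a statement about all Humbert surfaces $H_\Delta$, where $\Delta\equiv0,1\pmod4$ is a positive discriminant.

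\begin{mainthm}\label{humbert}
Suppose that $A$ is principally polarized and that $\End(A_{\overline K})=\bZ$. Let $S$ be a finite set of primes. For all but $O(\log^*X)$ discriminants $\Delta\leq X$, there is a place of good reduction, not above $S$, at which the reduction of $A$ lies on the reduction of $H_\Delta$.
\end{mainthm}

\subsection{A heuristic based on the heights of Humbert surfaces}
The equation of $H_\Delta$ has degree $O(\Delta^{3/2})$, and its logarithmic height has order $\Delta^{3/2}\log\Delta$. Suppose that $K=\bQ$. The value of this equation at $A$ should then be an integer with about $\Delta^{3/2}\log\Delta$ digits. A curve in $\cC(A,S)$ essentially forces one of these integers to be an $S$-unit. For random integers of these sizes, the probabilities of this event have a finite sum. We therefore expect $\cC(A,S)$ to be finite. The heuristic plays no part in the proofs.

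\subsection{Related results}
Ih's conjectures predict that special points are rarely integral with respect to a divisor; see \cite{BIR,GI}. Finiteness is known for singular moduli that are units \cite{Hab} or $S$-units \cite{HMR}. Habegger and Pazuki \cite{HP} proved it for curves of genus two with good reduction everywhere and complex multiplication by the maximal order of a cyclic quartic field containing a fixed real quadratic field. Schmid \cite{Sch} treated units in isogeny classes of elliptic curves. In higher dimension, a basic difficulty is that one Galois conjugate might be extremely close to the divisor. This occurs already for roots of unity; see \cite{Dim,Cheng}.

Charles \cite{Ch} showed that two elliptic curves become isogenous modulo infinitely many primes. Shankar and Tang \cite{ST} proved that abelian surfaces with real multiplication have infinitely many split reductions. This was extended to all abelian and K3 surfaces in \cite{SSTT,Tay}. The local estimates in these papers hold on average over the divisors, or outside a set of density zero. Theorem \ref{humbert} reduces the exceptional set to size $O(\log^*X)$. It therefore applies to very thin sequences, such as the powers of $4$. We need this strength for Theorem \ref{main}, since one curve gives information only about squares of divisors of one integer.

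\subsection{The strategy of the proof}
As in \cite{Ch}, we compare a global height with local contributions. There are three steps.
\begin{itemize}
\item We determine the height of $H_\Delta$ up to a constant factor. The upper bound gives a Liouville inequality for the distance from $A$ to each branch of $H_\Delta$.
\item We show that if one place carries a positive proportion of this height, then a single branch attains the Liouville bound up to a constant. Only boundedly many branches can do so with $\Delta\in[T,e^T]$. At finite places we use the lattices of classes that lift to a given order. We control multiplication by $p$ on them by Grothendieck--Messing theory and count their vectors by successive minima; both techniques are from \cite[\S4]{ST}.
\item A curve in $\cC(A,S)$ has a \emph{level} $m$. We show that $A$ is nearly integral with respect to a part of $H_{n^2}$ for \emph{every} divisor $n$ of $m$. If $m$ has many divisors, this contradicts the second step. The primes dividing $m$ are handled with the Hodge--Tate map and with the uniformity of the second step.
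\end{itemize}

\subsection{Organization of the paper}
Section \ref{setup} introduces the Humbert surfaces, bounds their heights from above, and states the local results. These are proved in \S\ref{arch} and \S\ref{finite}. Section \ref{global} contains the lower bound for heights, the study of Hecke orbits, and the proofs of the two theorems.

\subsection{Notation and conventions}\label{notation}
Throughout, $\End(A_{\overline K})=\bZ$. Theorem \ref{main} is unaffected by an isogeny of $A$, and both theorems are unaffected by a finite extension of $K$. So we assume that $A$ has a principal polarization $\theta$ and split semistable reduction. By Serre's open image theorem \cite{Se}, there is an $M\geq3$ such that the Galois image on the Tate module contains
\[\widehat\Gamma(M)=\ker\bigl(\Sp_4(\widehat\bZ)\to\Sp_4(\bZ/M)\bigr).\]
This remains true when we replace $K$ by $K(A[M])$, as we now do.

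For a place $w$ of $K$, the absolute value $|\cdot|_w$ extends the usual one on $\bQ$, the field $\bC_w$ is the completed algebraic closure of $K_w$, and $d_w=[K_w:\bQ_w]/[K:\bQ]$. For a polynomial $F$, we write $\|F\|_w$ for the largest absolute value of a coefficient and $h(F)$ for the logarithmic projective height. For $t\geq1$, put
\[\eta(t)=t^{3/2}\log(2t).\]
From now on, implied constants depend only on $A$ and on fixed choices, unless indicated otherwise. In particular, they do not depend on the place $w$.

\section{Humbert surfaces and their equations}\label{setup}
In this section we attach a polynomial to each Humbert surface and state what we shall prove about its value at $A$.

\subsection{The Siegel threefold and the Humbert surfaces}
Let $(B,\theta)$ be a principally polarized abelian surface over an algebraically closed field. The group $N(B)=\NS(B)/\bZ\theta$ has rank at most $5$. It carries the positive definite form $Q(c)=(c\cdot\theta)^2-2c^2$; see \cite{Ka}. In characteristic zero, $H_\Delta$ is the locus where $N(B)$ has a primitive element with $Q=\Delta$. It is a geometrically irreducible surface defined over $\bQ$.

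For $\tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\\tau_2&\tau_3\end{smallmatrix}\right)\in\bH_2$ and $\lambda\in\bR^5$, put
\[L_\lambda(\tau)=\lambda_1\tau_1+\lambda_2\tau_2+\lambda_3\tau_3+\lambda_4(\tau_2^2-\tau_1\tau_3)+\lambda_5,\qquad Q(\lambda)=\lambda_2^2-4\lambda_1\lambda_3-4\lambda_4\lambda_5.\]
The form $Q$ has signature $(3,2)$. The real solutions of $L_\lambda(\tau)=0$ form a three-dimensional space on which $Q$ is positive definite. For $B_\tau=\bC^2/(\bZ^2+\tau\bZ^2)$, the integral solutions form the lattice $N(B_\tau)$; see \cite[Chapter IX]{vdG2}.

Let $\omega$ be the Hodge line bundle. The ring of Siegel modular forms of even weight over $\bQ$ is a polynomial ring $\bigoplus_kR_k=\bQ[\psi_4,\psi_6,\chi_{10},\chi_{12}]$, whose Proj is the Satake compactification. We take Igusa's generators \cite{Ig}, which are defined over $\bZ$. Let $F_\Delta$ be the primitive irreducible polynomial with integer coefficients in these four variables that defines $H_\Delta$. Thus $F_1=\chi_{10}$. By a theorem of van der Geer \cite{vdG1}, some nonzero form vanishing on $H_\Delta$ has weight proportional to the $\Delta$-th coefficient of the Eisenstein series of weight $5/2$. Hence the weight $k_\Delta$ of $F_\Delta$ satisfies
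\[k_\Delta\ll\Delta^{3/2}.\]

Let $Y=\Gamma(M)\backslash\bH_2$, viewed over $K$, and let $G=\Sp_4(\bZ/M)$. The moduli scheme $\cY$ over $\cO_K[1/M]$ is smooth with geometrically irreducible fibres, and $\omega$ is ample on it \cite[Chapters IV, V]{FC}. The points of $Y$ above $A$ are $K$-rational.

Fix a nonzero $2$-form on $A$ at which the four generators take integral values, and let $x\in\cO_K^4$ be the vector of these values. The generators define a map from the $\mathbb G_m$-torsor of $\omega$ over $Y$ to affine $4$-space. It is \'etale above $x$, because $A$ has no automorphisms other than $\pm1$. So for each place $w$ there is an open polydisc $U_w\subset\bC_w^4$ centered at $x$, with an analytic family of principally polarized surfaces $A_u$ having invariants $u\in U_w$. We take the radius to be $1$ for almost all $w$. We may shrink finitely many of the $U_w$.

\subsection{An upper bound for the height}

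\begin{proposition}\label{upper}
We have $h(F_\Delta)\ll\eta(\Delta)$.
\end{proposition}

\begin{proof}
We may assume that $\Delta$ is large. Write $\Delta=b^2+4a$ with $b\in\{0,1\}$. For $2\leq n\leq\Delta^4$, put
\[P_n=\begin{pmatrix}n&1\\1&an+b\end{pmatrix}.\]
The matrices $\tau=zP_n$, with $z$ in the upper half plane, satisfy $a\tau_1+b\tau_2-\tau_3=0$. Their image is therefore a modular curve $Z_n\subset H_\Delta$. If $z$ is not quadratic over $\bQ$, then $N(B_\tau)$ consists of the $\lambda$ with $\lambda_4=\lambda_5=0$ and $n\lambda_1+\lambda_2+(an+b)\lambda_3=0$. This lattice has determinant $4\det P_n$. Hence the curves $Z_n$ are distinct.

There is an isogeny $B_\tau\to E_z^2$ of degree $\det P_n$, where $E_z=\bC/(\bZ+z\bZ)$. Taking $j(E_z)$ to be a root of unity, we get infinitely many points on $Z_n$ of Faltings height $O(\log\Delta)$. By Faltings' comparison of heights \cite{Fal}, their Weil heights are also $O(\log\Delta)$.

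Put $k=k_\Delta$, and let $W\subset R_{2k}$ be the space of forms vanishing at all these points. A form in $R_{2k}$ that is prime to $F_\Delta$ vanishes on $O(k^2)=O(\Delta^3)$ curves in $H_\Delta$, by B\'ezout's theorem. So $W=F_\Delta R_k$, and $\dim W\gg\dim R_{2k}$. In the basis of monomials, $W$ is cut out by at most $\dim R_{2k}$ linear forms over $\overline{\bQ}$, each of height $O(k\log\Delta)$. The height of $W$ is thus $O(\dim R_{2k}\cdot k\log\Delta)$. By Siegel's lemma \cite[\S2.9]{BG}, the space $W$ contains a nonzero polynomial of height $O(k\log\Delta)$. Gelfond's inequality \cite[\S1.6]{BG} gives the same bound for its factor $F_\Delta$.
\end{proof}

Since $N(A_{\overline K})=0$, we have $F_\Delta(x)\neq0$. Define the \emph{local contribution}
\[m_w(\Delta)=\log\bigl(\|F_\Delta\|_w/|F_\Delta(x)|_w\bigr).\]
It is nonnegative at finite places, and at least $-O(k_\Delta)$ at archimedean places. The product formula and Proposition \ref{upper} give
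\begin{equation}\label{product}
\sum_wd_w\,m_w(\Delta)=h(F_\Delta),\qquad m_w(\Delta)\ll\eta(\Delta).
\end{equation}
Expanding $F_\Delta$ at $x$, we obtain the Liouville inequality
\begin{equation}\label{liouville}
-\log|u-x|_w\ll\eta(\Delta)\qquad\text{for all }u\in U_w\text{ with }F_\Delta(u)=0.
\end{equation}

\subsection{The local results}
The following theorem is the goal of the next two sections.

\begin{theorem}\label{local}
For $0<\epsilon<1$ there is a $T_0(\epsilon)$ with the following property. For every place $w$ and every $T\geq T_0(\epsilon)$, the number of $\Delta\in[T,e^T]$ with $m_w(\Delta)\geq\epsilon\,\eta(\Delta)$ is $O(\epsilon^{-6})$.
\end{theorem}

To prove it, we index the branches of the Humbert surfaces near $x$ by vectors in a lattice.

\begin{proposition}\label{lattice}
For each place $w$ there is a lattice $\Lambda_w$ of rank at most $5$, with an integral quadratic form $Q$ and a Euclidean norm $|\cdot|$ whose square is integral, and for each nonzero $\lambda\in\Lambda_w$ there is an analytic function $f_\lambda$ on $U_w$ with $|f_\lambda|_w\leq1$, such that the following hold. Put
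\[s(\lambda)=-\log|f_\lambda(x)|_w,\qquad \Lambda_w(\Delta)=\{\lambda:Q(\lambda)=\Delta\text{ and }f_\lambda\text{ has a zero in }U_w\}.\]
\begin{enumerate}
\item Every zero of $F_\Delta$ in $U_w$ is a zero of $f_\lambda$ for some $\lambda\in\Lambda_w(\Delta)$. Every $\lambda\in\Lambda_w(\Delta)$ has $|\lambda|\asymp\sqrt\Delta$.
\item We have $s(\lambda)\ll\eta(|\lambda|^2)$ for all $\lambda\neq0$.
\item Suppose that $a_0\lambda_0=a_1\lambda_1+\dots+a_r\lambda_r$, where $r\leq5$, and the integers $a_i$ and vectors $\lambda_i$ are nonzero and of size at most $R$. Then $s(\nu\lambda_0)\geq\min_{i\geq1}s(\lambda_i)-O(\log R)$.
\item For every $\epsilon>0$ there is a $\kappa>0$ such that $\#\{\lambda\in\Lambda_w(\Delta):s(\lambda)\geq\epsilon\log\Delta\}\ll_\epsilon\Delta^{3/2-\kappa}$.
\item The vectors with $|\lambda|\leq R$ and $s(\lambda)\geq C_1\log R$ span a real space of dimension at most $3$, on which $Q\asymp|\cdot|^2$.
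\end{enumerate}
Here $R\geq2$ is arbitrary. The integer $\nu\geq1$ and the numbers $\kappa$ and $C_1$ do not depend on $w$.
\end{proposition}

In proving (4) we use the \emph{divisor bound}: an ellipse given by an equation with integer coefficients of size $\Delta^{O(1)}$ has $\Delta^{o(1)}$ integral points. Indeed, completing squares reduces the equation to $X^2+aY^2=b$ with $1\leq a\leq\Delta^{O(1)}$ and $0\leq b\leq\Delta^{O(1)}$.

\section{Archimedean places and singular relations}\label{arch}
We prove Proposition \ref{lattice} when $w$ is archimedean.

\subsection{The distance to a branch}
Shrink $U_w$ so that the period matrix $\tau(u)$ of $A_u$ stays in a compact subset of $\bH_2$, and write $\tau=\tau(x)$. Take $\Lambda_w=\bZ^5$ with its usual norm. Put $f_\lambda(u)=L_\lambda(\tau(u))/(C|\lambda|)$, where $C$ is so large that $|f_\lambda|\leq1$.

Property (1) holds because $Q$ is uniformly positive definite on the spaces $\{\lambda:L_\lambda(\tau(u))=0\}$. Property (3) holds for any $\nu$, by the triangle inequality.

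If $\lambda$ is real and $L_\lambda$ has zero gradient at $\tau$, then taking imaginary parts gives $\lambda_4=0$, and so $\lambda_1=\lambda_2=\lambda_3=0$. Hence the value and the gradient of $L_\lambda$ at $\tau$ vanish together only for $\lambda=0$. By compactness, if $s(\lambda)$ is large, then $f_\lambda$ has a zero $u$ with $|u-x|\ll e^{-s(\lambda)}$. The surface $A_u$ lies on some $H_{\Delta}$ with $\Delta\leq Q(\lambda)$. Property (2) now follows from \eqref{liouville}.

For (5), choose a basis of the span from among the given vectors. They are integral and of size at most $R$, so every unit vector $\xi$ in the span is a combination of them with coefficients $O(R^5)$. Thus $|L_\xi(\tau)|\ll R^{6-C_1}$. If $C_1$ is large, then $\xi$ is close to the space $\{\lambda:L_\lambda(\tau)=0\}$, and so $Q(\xi)\asymp1$. A positive definite subspace has dimension at most $3$.

\subsection{Counting the branches near a point}
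It remains to prove (4). Put $\delta=\Delta^{-\epsilon}$. The vectors to be counted satisfy $|\lambda|\ll\sqrt\Delta$ and $|L_\lambda(\tau)|\ll\delta\sqrt\Delta$. The linear form $\phi(\lambda)=\operatorname{Re}L_\lambda(\tau)$ has last coefficient $1$. By Dirichlet's theorem, there are an integer $1\leq q\leq\delta^{-1/2}$ and a nonzero integral linear form $\ell$ with $\|\ell-q\phi\|\ll\delta^{1/8}$. On our vectors, $\ell$ takes $V\ll1+\delta^{1/8}\sqrt\Delta$ values.

Fix rational coordinates $y_1,\dots,y_5$, integral on $\bZ^5$, such that $Q$ is positive definite on $\{y_4=y_5=0\}$. Suppose first that $\ell$ is nonzero on this subspace. Fixing $y_4$, $y_5$ and $\ell$ then confines $\lambda$ to an ellipse. Otherwise $\ell$ is a form in $y_4$ and $y_5$. Then $(y_4,y_5)$ takes $O(V\sqrt\Delta)$ values, and fixing $y_3$ as well confines $\lambda$ to an ellipse. In both cases there are $O(V\Delta)$ ellipses, and the divisor bound gives (4).

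\section{N\'eron--Severi classes and contributions at finite places}\label{finite}
We prove Proposition \ref{lattice} for a place $w$ above a prime $p$, and then deduce Theorem \ref{local}. At finite places $Q$ will be positive definite, and we put $|\lambda|=\sqrt{Q(\lambda)}$.

\subsection{Deformation theory}
Suppose that $A$ has good reduction at $w$. Let $\cO$ be the ring of integers of the completed maximal unramified extension of $K_w$. Let $\overline A$ be the geometric special fibre, and put $\Lambda_w=N(\overline A)$. We regard classes in $\NS$ as symmetric homomorphisms to the dual surface.

The deformation ring $\mathcal R$ of $(\overline A,\theta)$ is a power series ring in three variables over the Witt vectors. For $\lambda\neq0$, the locus where $\lambda$ deforms is cut out by a single element $f_\lambda\in\mathcal R$ \cite[Theorem 2.3.3]{Oo}. This element is not divisible by $p$, because the generic surface in characteristic $p$ has full symplectic monodromy, and hence Picard number one. It is squarefree, because the Kodaira--Spencer isomorphism shows that its zero locus is smooth in characteristic zero. We may assume that all the $A_u$ reduce to $\overline A$, and we pull $f_\lambda$ back to $U_w$. For $0\neq a\in\cO$, the class $\lambda$ lifts to $A$ modulo $a$ exactly when $s(\lambda)\geq-\log|a|_w$. Therefore
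\[\Lambda_{w,\sigma}=\{0\}\cup\{\lambda:s(\lambda)\geq\sigma\}\]
is a subgroup. Property (1) holds because specialization preserves $Q$.

\begin{lemma}
Properties (2) and (3) hold at the places of good reduction.
\end{lemma}

\begin{proof}
Let $\Delta$ range over the discriminants for which $Q(\lambda)/\Delta$ is the square of an integer. The product of the $F_\Delta$ vanishes at every zero of $f_\lambda$ in characteristic zero. Since $f_\lambda$ is squarefree and prime to $p$, it divides this product in $\mathcal R$. Our $2$-form generates the integral Hodge bundle for almost all $w$. Thus \eqref{product} gives
\[s(\lambda)\leq\sum_\Delta\bigl(m_w(\Delta)+O(k_\Delta)\bigr)\ll\eta(Q(\lambda)),\]
which is (2).

For (3) we argue as in \cite[\S4.1]{ST}. Put $I=p\cO$ if $p$ is odd and $w$ is unramified, and $I=p^2\cO$ otherwise. Choose $\nu$ so that all classes in $\nu\Lambda_w$ lift modulo $I$. In the first case this is no condition. In each of the finitely many other cases, it suffices that $\nu$ be divisible by a large power of $p$.

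The ideal $I$ has topologically nilpotent divided powers. By Grothendieck--Messing theory \cite{Me}, there is an additive map $o:\nu\Lambda_w\to\cO$ such that, for $a\in I$, a class $\mu$ lifts modulo $a$ exactly when $o(\mu)\in a\cO$. Hence
\[s(\nu\lambda_0)\geq s(\nu a_0\lambda_0)+\log|a_0|_w\geq\min_{i\geq1}s(\lambda_i)-\log R.\qedhere\]
\end{proof}

The next lemma is an analogue of a familiar congruence for singular moduli; compare \cite{GZ}.

\begin{lemma}\label{gram}
Among any four independent vectors in $\Lambda_{w,\sigma}$, one has $|\lambda|\gg e^{\sigma/8}$.
\end{lemma}

\begin{proof}
The four classes lift modulo some $a$ with $|a|_w\leq e^{-\sigma}$. After doubling, they and $\theta$ come from five line bundles on $A$ modulo $a$. The Chern classes of these lie in $\Fil^1H^2_{\mathrm{dR}}$. On this module the cup product factors through $\Fil^1/\Fil^2$, which is free of rank $4$. So $a$ divides the determinant of the $5\times5$ intersection matrix. Up to a fixed power of $2$, this determinant is the Gram determinant of the four vectors for $Q$. It is a nonzero integer, so its absolute value is at least $e^\sigma$. Now apply Hadamard's inequality.
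\end{proof}

Property (5) follows at once. For (4), take $\sigma=\epsilon\log\Delta$, and let $1\leq\mu_1\leq\mu_2\leq\cdots$ be the successive minima of $\Lambda_{w,\sigma}$. In a reduced basis, a vector with $Q=\Delta$ has coordinates $y_i\ll\sqrt\Delta/\mu_i$. In particular it involves only basis vectors of length $O(\sqrt\Delta)$. Fix all coordinates except the first two and apply the divisor bound. By Lemma \ref{gram}, the number of such vectors is
\[\ll\Delta^{1/2+o(1)}\bigl(1+\Delta^{1/2-\epsilon/8}\bigr)^2,\]
which gives (4).

\subsection{Places of bad reduction}
There are finitely many of these. We shrink $U_w$ and use uniformization in families \cite[Chapters II--IV]{FC}.

Suppose that the toric rank is $1$. Then $A_u$ is uniformized by an extension of an elliptic curve $E_u$ by $\mathbb G_m$. This extension is classified by a point $P_u\in E_u$, which varies analytically. A real quadratic field cannot act on a character group of rank one. So $N(A_u)\neq0$ only if $A_u$ is not simple, which happens exactly when $P_u$ is torsion. The point $P_x$ is not torsion. Some multiple of it is therefore nonzero and lies in a small neighbourhood of the origin that contains no nonzero torsion point. The same holds for $P_u$ when $u$ is near $x$. After shrinking $U_w$, we may take $\Lambda_w=0$.

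Suppose that the toric rank is $2$. Then $A_u$ is a quotient of $\mathbb G_m^2$ with symmetric period matrix $\left(\begin{smallmatrix}q_1&q_2\\q_2&q_3\end{smallmatrix}\right)$. The $q_i$ are local coordinates on $Y$, and we may assume that their absolute values are constant on $U_w$. Write $q^\lambda=q_1^{\lambda_1}q_2^{\lambda_2}q_3^{\lambda_3}$ for $\lambda\in\bZ^3$. Then $N(A_u)=\{\lambda:q^\lambda(u)=1\}$, with the form $Q=\lambda_2^2-4\lambda_1\lambda_3$. Put
\[\Lambda_w=\{\lambda\in\bZ^3:|q^\lambda|_w=1\},\qquad f_\lambda=q^\lambda-1.\]
The matrix of valuations of the periods is positive definite. So $\Lambda_w$ has rank at most $2$, and $Q$ is positive definite on it. This gives (1), (4) and (5).

For (3), enlarge $\nu$ so that the $\nu$-th power of every unit of $K_w$ lies in $1+p^2\cO$, and take logarithms. For (2), suppose that $s(\lambda)$ exceeds a large multiple of $\log(2|\lambda|)$. By moving one coordinate $q_i$ with $\lambda_i\neq0$, we find a zero $u$ of $f_\lambda$ with $|u-x|_w\ll|\lambda|e^{-s(\lambda)}$. Then \eqref{liouville} applies. This completes the proof of Proposition \ref{lattice}.

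\subsection{Geometry of numbers and the proof of Theorem \ref{local}}
Here $w$ is any place, and (1)--(5) refer to Proposition \ref{lattice}.

\begin{lemma}\label{single}
Suppose that $\Delta$ is large in terms of $\epsilon$ and that $m_w(\Delta)\geq\epsilon\,\eta(\Delta)$. Then some $\lambda\in\Lambda_w(\Delta)$ has $s(\lambda)\gg\epsilon^3\eta(\Delta)$.
\end{lemma}

\begin{proof}
The supremum of $|F_\Delta|_w$ on $U_w$ is at least $e^{-O(k_\Delta)}\|F_\Delta\|_w$. Choose a line through $x$ on which the supremum is the same, and identify its intersection with $U_w$ with the disc $|t|_w<1$. Let $t_i$ be the zeros of $F_\Delta$ in this disc, with multiplicity. There are at most $k_\Delta$ of them, and Jensen's formula gives
\[m_w(\Delta)\leq O(k_\Delta)+\sum_i\log|t_i|_w^{-1}.\]
Let $\epsilon'$ be a small constant multiple of $\epsilon$. The zeros with $|t_i|_w\geq\Delta^{-\epsilon'}$ contribute at most $\epsilon\,\eta(\Delta)/4$.

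Since $F_\Delta$ is squarefree, (1) shows that it divides $\prod_{\lambda\in\Lambda_w(\Delta)}f_\lambda$ locally on $U_w$. By the Schwarz lemma, the sum of $\log|t|_w^{-1}$ over the zeros of one $f_\lambda$ in the disc is at most $s(\lambda)$. The remaining $t_i$ therefore contribute at most the sum of $s(\lambda)$ over those $\lambda\in\Lambda_w(\Delta)$ with $s(\lambda)\geq\epsilon'\log\Delta$. Fix a large constant $C_2$. By (4), the terms with $s(\lambda)<C_2\log\Delta$ sum to $O_\epsilon(\Delta^{3/2-\kappa}\log\Delta)$. Hence
\begin{equation}\label{tail}
\sum_{\lambda\in\Lambda_w(\Delta),\ s(\lambda)\geq C_2\log\Delta}s(\lambda)\geq\epsilon\,\eta(\Delta)/2.
\end{equation}

Let $s_0$ be the largest term, so that $s_0\ll\eta(\Delta)$ by (2). For $C_2\log\Delta\leq\sigma\leq s_0$, consider the $\lambda\in\Lambda_w(\Delta)$ with $s(\lambda)\geq\sigma$. For two distinct such vectors, (3) and (2) give
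\[\sigma/2\leq s(\nu(\lambda-\lambda'))\ll|\lambda-\lambda'|^3\log\Delta.\]
By (5), all of them lie on the sphere $Q=\Delta$ in a space of dimension at most $3$. Their number is therefore $O((\eta(\Delta)/\sigma)^{2/3})$. Summing over dyadic ranges of $\sigma$, we find that the left side of \eqref{tail} is $O(\eta(\Delta)^{2/3}s_0^{1/3})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For each $\Delta$ to be counted, Lemma \ref{single} gives a vector $\lambda_\Delta\in\Lambda_w(\Delta)$ with $s(\lambda_\Delta)\geq\delta\,\eta(\Delta)$, where $\delta\asymp\epsilon^3$ and $\delta<1$.

First consider those $\Delta$ in an interval $[X,2X]$. By (3) and (2), their vectors are at distance $\gg\delta^{1/3}\sqrt X$ from each other. They have length $O(\sqrt X)$, so there are $O(\delta^{-5/3})$ of them.

Next let $B$ be a large constant multiple of $\delta^{-2/3}$. We claim that no six of our discriminants satisfy $\Delta_{i+1}\geq B\Delta_i$ for $1\leq i\leq5$. Their six vectors would be dependent. By Cramer's rule, there would be an integral relation among them with coefficients $e^{O(T)}$. Let $i$ be the least index occurring in this relation. Then (3) gives
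\[s(\nu\lambda_{\Delta_i})\geq\delta\,\eta(\Delta_{i+1})-O(T)\geq\delta B^{3/2}\eta(\Delta_i)-O(T).\]
As $\eta(\Delta_i)\geq T^{3/2}$, this contradicts (2).

The discriminants are thus covered by five intervals $[X,BX]$. Their number is $O(\delta^{-5/3}\log B)=O(\epsilon^{-6})$.
\end{proof}

\section{Proof of the main theorems}\label{global}
We now compare the local results with a lower bound for the height, and apply the outcome to Hecke orbits.

\subsection{Modular polynomials and the height of a Humbert surface}

\begin{proposition}\label{lower}
For large $\Delta$ we have $h(F_\Delta)\gg\eta(\Delta)$.
\end{proposition}

\begin{proof}
For a product of elliptic curves, $N(E\times E')=\bZ\oplus\Hom(E,E')$ with $Q(t,\varphi)=t^2+4\deg\varphi$. Hence $H_\Delta$ contains the modular curve $\Phi_n(j,j')=0$ in $H_1$ whenever $n=(\Delta-t^2)/4$ is a positive integer.

Restrict $F_\Delta$ to $H_1$ by a fixed substitution of rational functions in $j$ and $j'$, and clear denominators. We get a nonzero polynomial of degree $O(k_\Delta)$ and height at most $h(F_\Delta)+O(k_\Delta)$. It is divisible by all these $\Phi_n$. Gelfond's inequality gives $\sum_nh(\Phi_n)\leq h(F_\Delta)+O(\Delta^{3/2})$. By Cohen's theorem \cite{Co}, $h(\Phi_n)\gg n\log n$ for large $n$. Now sum over $0\leq t\leq\sqrt\Delta/2$ with $t\equiv\Delta\pmod2$.
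\end{proof}

The Galois image of $A$ need not be full, so we must also consider parts of the preimage of $H_\Delta$ in $Y$. A \emph{divisor over $H_\Delta$} is a nonzero reduced divisor $D$ on $Y$, defined over $K$ and contained in this preimage. Let $\cD$ be its closure in $\cY$. If $y\in\cY(\cO_{K_v})$, put $i_v(y,D)=-\log|f(y)|_v$, where $f$ is a local equation of $\cD$.

\begin{lemma}\label{level}
There are a constant $c_0>0$ and a finite set of places $\cS_0$, containing the archimedean places, the places of bad reduction and those dividing $2M$, with the following properties. Let $D$ be a divisor over $H_\Delta$, and let $y\in Y(K)$ lie above $A$.
\begin{enumerate}
\item For some $1\leq k\ll\Delta^{3/2}$, the sheaf $\omega^k(-\cD)$ is generated by its global sections over $\cO_{K,\cS_0}$.
\item Let $\Delta$ exceed a constant, and let $\cS\supset\cS_0$ be finite. If $\sum_{v\notin\cS}i_v(y,D)\leq c_0\eta(\Delta)$, then $\sum_{w\in\cS}m_w^+(\Delta)\geq c_0\eta(\Delta)$, where $m_w^+=\max(m_w,0)$.
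\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline Y$ be a smooth projective compactification of $Y$ that maps to the Satake compactification. We have $H^1(\Gamma(M),\bQ)=0$ by \cite{BMS}. So $\Pic(\overline Y)$ is finitely generated, and its numerically trivial classes are torsion. Choose divisors $E_i$ that generate it and avoid the points above $A$. The closure $\overline D$ is effective and has degree $O(k_\Delta)$ with respect to a fixed ample class. Therefore
\[\overline D=\sum_ia_iE_i+\operatorname{div}(f),\qquad f\in K(Y)^\times,\quad a_i\ll k_\Delta.\]

Choose $\cS_0$ so that $\cO_{K,\cS_0}$ is principal. We also require that, outside $\cS_0$, the closures of the $E_i$ avoid the points above $A$, our $2$-form generates the Hodge bundle, and the four generators stay algebraically independent on each fibre of $\cY$. The fibres are integral, so the relation above holds on $\cY$ up to multiples of fibres. Since $\omega$ is ample, a fixed power of it makes all the sheaves $\cO(\pm E_i)$ globally generated. This proves (1).

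Let $\gamma\in G$. For $v\notin\cS_0$ the multiple of the fibre cancels, and
\begin{equation}\label{outside}
\log|f(\gamma y)/f(y)|_v=i_v(y,D)-i_v(\gamma y,D).
\end{equation}
For $w\in\cS_0$ we claim that
\begin{equation}\label{inside}
\log|f(\gamma y)/f(y)|_w\leq m_w(\Delta)+O(k_\Delta).
\end{equation}
We may assume that $\gamma y\neq y$. Fix a smooth projective curve $Z\subset\overline Y$ through these two points. By the symmetry of N\'eron's local symbol \cite[Chapter 11]{La}, the left side equals $\sum_P\ord_P(f|_Z)\,\psi(P)$, where $\psi$ is a fixed Weil function for the divisor $(y)-(\gamma y)$ on $Z$. The points on the $E_i$ contribute $O(k_\Delta)$. Fix a small disc $|t|_w<1$ in $Z$ centered at $y$. The points of $\overline D\cdot Z$ contribute at most $O(k_\Delta)$ plus the sum of $\log|t(P)|_w^{-1}$ over those in the disc. On this disc, $F_\Delta$ vanishes along $D\cdot Z$ and is bounded by $e^{O(k_\Delta)}\|F_\Delta\|_w$. The Schwarz lemma now gives \eqref{inside}.

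By \eqref{outside}, \eqref{inside} and the product formula,
\[\sum_{v\notin\cS_0}d_v\,i_v(\gamma y,D)\leq\sum_{v\notin\cS_0}d_v\,i_v(y,D)+\sum_{w\in\cS_0}m_w^+(\Delta)+O(k_\Delta).\]
Outside $\cS_0$, the divisor of $F_\Delta$ on $\cY$ has no vertical component. It lies between $\cD$ and $|G|\sum_\gamma\gamma^*\cD$, because $G$ permutes the components over $H_\Delta$ transitively. Hence $i_v(y,D)\leq m_v(\Delta)\leq|G|\sum_\gamma i_v(\gamma y,D)$. Together with \eqref{product}, this yields
\[h(F_\Delta)\ll\sum_{v\notin\cS}i_v(y,D)+\sum_{w\in\cS}m_w^+(\Delta)+\Delta^{3/2}.\]
Now (2) follows from Proposition \ref{lower}.
\end{proof}

Call $\Delta$ \emph{exceptional for $\cS$} if $\sum_{v\notin\cS}i_v(y,D)\leq c_0\eta(\Delta)$ for some $y$ above $A$ and some divisor $D$ over $H_\Delta$.

\begin{theorem}\label{exceptional}
For every $r$ there is a $T_1(r)$ with the following property. If $\cS\supset\cS_0$ has at most $r$ elements and $T\geq T_1(r)$, then $O(r^7)$ discriminants in $[T,e^T]$ are exceptional for $\cS$.
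\end{theorem}

\begin{proof}
By Lemma \ref{level}, a large exceptional $\Delta$ has $m_w(\Delta)\geq(c_0/r)\eta(\Delta)$ for some $w\in\cS$. Apply Theorem \ref{local} at each of these places.
\end{proof}

\begin{proof}[Proof of Theorem \ref{humbert}]
Let $\cS$ consist of $\cS_0$ and the places above $S$. If the conclusion fails for $\Delta$, then $\Delta$ is exceptional for $\cS$. The interval $[T_1(|\cS|),X]$ is covered by $O(\log^*X)$ intervals $[T,e^T]$. Apply Theorem \ref{exceptional}.
\end{proof}

\subsection{Hecke orbits}
For positive integers $b\mid m$, put $g_{m,b}=\diag(mb,m,1,b)\in\GSp_4(\bQ)$. It acts on $\bH_2$ by
\[(\tau_1,\tau_2,\tau_3)\mapsto(mb\,\tau_1,\ m\tau_2,\ (m/b)\tau_3).\]
For $y\in Y$ with period matrix $\tau$, let $T_{m,b}(y)$ consist of the surfaces with period matrices $g_{m,b}\gamma\tau$, where $\gamma\in\Gamma(M)$. They are the quotients of $B_\tau$ by the members of one $\widehat\Gamma(M)$-orbit of subgroups with elementary divisors $1,b,m,mb$. These subgroups are parametrized by a finite \'etale cover of $\cY[1/m]$. The cover is defined over $K$, because $g_{m,b}$ commutes with the similitudes $\diag(1,1,u,u)$.

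Let $D_n$ be the union of the $K$-conjugates of the image of $\{\tau_2=1/n\}$ in $Y$. The relation $n\tau_2-1=0$ is primitive with $Q=n^2$, so $D_n$ is a divisor over $H_{n^2}$.

Fix a place $v\notin\cS_0$ above $p$, and an integral point $y\in\cY(\overline{\bZ}_p)$ at $v$. Call $T_{m,b}(y)$ \emph{good} if all its members are Jacobians of curves with good reduction. The form $\chi_{10}$ is then a unit at each member, since it is a unit multiple of the discriminant of the curve.

\begin{lemma}\label{away}
Suppose that $p\nmid m$ and that $T_{m,b}(y)$ is good. If $n\mid m$, then the reduction of $y$ does not lie on $\cD_n$.
\end{lemma}

\begin{proof}
The matrix $g_{m,b}$ takes $\{\tau_2=1/n\}$ into $\{\tau_2\in\bZ\}$, which lies over $H_1$. Pull $\chi_{10}$ back to the finite \'etale cover by the quotient map, and take its norm to $\cY[1/m]$. This section vanishes on $D_n$, and hence on $\cD_n$. It is a unit at $y$.
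\end{proof}

When $p\mid m$ the Hecke correspondence is not finite modulo $p$, and we prove an inequality instead. Let $m_p$ and $b_p$ be the $p$-parts of $m$ and $b$. Normalize the valuation by $\ord(p)=1$.

\begin{lemma}\label{atp}
Let $y\in\cY(\cO_{K_v})$, and suppose that $T_{m,b}(y)$ is good. If $n\mid m$ and $m_p\mid n$, then
\[i_v(y,D_n)\ll n^3\,\frac{\log m_p}{p}.\]
\end{lemma}

\begin{proof}
By Lemma \ref{away} we may assume that $p\mid m$. Put $g=g_{m_p,b_p}$ and $n'=n/m_p$. The maps $\tau\mapsto g\gamma\tau$, for $\gamma\in\Gamma(M)$, define a correspondence $T$ from $Y$ to itself over $K$. Its degree $N$ is the index of $\Gamma'=\Gamma(M)\cap g^{-1}\Gamma(M)g$ in $\Gamma(M)$. Up to a bounded factor, this is the product of the values of the positive roots at $g$. So $N\ll m_p^3b_p$. Let $z_1,\dots,z_N$ be the points of $T(y)$, and let $\varphi_i:B\to B_i$ be the corresponding isogenies. The proof has three parts.

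\smallskip
(a) \emph{We have $T^*D_{n'}\geq b_pD_n$.} Consider the one-parameter group of symplectic matrices
\[\gamma_t=\begin{pmatrix}1&0&0&0\\t&1&0&0\\nt&0&1&-t\\0&0&0&1\end{pmatrix}.\]
It preserves $\{\tau_2=1/n\}$, and $g$ takes this set to $\{\tau_2=1/n'\}$. The $(3,1)$ entry of $g\gamma_tg^{-1}$ is $n't/b_p$. So the elements $\gamma_{Mt}$ with $0\leq t<b_p$ lie in distinct cosets of $\Gamma'$. This gives the multiplicity along the image of $\{\tau_2=1/n\}$, and hence along its conjugates.

\smallskip
(b) \emph{We have}
\begin{equation}\label{excess}
b_p\,\frac{i_v(y,D_n)}{\log p}\ll n'^3\sum_{i=1}^N\bigl(\ord\det\varphi_i^*-\ord b_p\bigr),
\end{equation}
\emph{where $\varphi_i^*$ is the map on integral invariant differentials.}
The group $\widehat\Gamma(M)$ is a product over the primes, and $g$ normalizes its factors away from $p$. So the members of $T_{m/m_p,b/b_p}(z_i)$ belong to $T_{m,b}(y)$. By Lemma \ref{away}, no $z_i$ meets $\cD_{n'}$. By Lemma \ref{level}(1), over a finite extension of $\cO_{K_v}$ there is a section $\Psi$ of $\omega^k$, with $k\ll n'^3$, that vanishes on $\cD_{n'}$ and is a unit at every $z_i$.

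On the generic fibre, let $\Phi$ be the section of $\omega^{kN}$ obtained by multiplying the pullbacks of $\Psi$ under the $N$ isogenies of $T$. By (a), it vanishes to order at least $b_p$ along $D_n$. Its valuation at $y$ is $k\sum_i\ord\det\varphi_i^*$.

At the generic point of the special fibre the reduction is ordinary. There, $p^{\ord\det\varphi^*}$ is the order of the multiplicative part of $\ker\varphi$. The kernel contains a copy of $(\bZ/b_p)^3$, and the multiplicative part has index $b_p^2$ in the $b_p$-torsion. So this order is at least $b_p$. Thus $\Phi$ has valuation at least $kN\ord b_p$ along the special fibre. Subtracting this vertical part from its divisor gives \eqref{excess}.

\smallskip
(c) \emph{The average of $\ord\det\varphi_i^*-\ord b_p$ is at most $O(\ord(m_p)/p)$.}
Let $\alpha:T_p(B^\vee)\to\Omega_B$ be the Hodge--Tate map, where $\Omega_B$ is the module of invariant differentials over $\cO_{\bC_p}$. It is functorial. By a theorem of Fargues \cite{Far}, the cokernel of its linear extension is killed by $p^{1/(p-1)}$.

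For each $i$ there is a symplectic basis $e_1,e_2,f_1,f_2$ of $T_p(B^\vee)$ such that the image of $\varphi_i^\vee$ is spanned by $e_1$, $b_pe_2$, $m_pf_2$ and $m_pb_pf_1$. Functoriality gives
\[\ord\det\varphi_i^*\leq\ord b_p+\ord\bigl(\alpha(e_1)\wedge\alpha(e_2)\bigr).\]
The $\varphi_i$ form one orbit under $\Sp_4(\bZ_p)$, so we may average over symplectic bases.

Since $p$ is odd, $\bigwedge^2T_p(B^\vee)$ is the direct sum of its primitive part and the line spanned by the polarization. The map $\bigwedge^2\alpha$ kills this line, because the Hodge--Tate filtration is Lagrangian. By Fargues' theorem, the primitive classes whose image has valuation greater than $2/(p-1)$ form a proper submodule. They therefore lie in a hyperplane modulo $p$. The Lagrangian planes in $\bF_p^4$ are the points of a smooth quadric threefold, and a hyperplane contains a proportion $O(1/p)$ of them. For these bases we use the trivial bound $\ord\det\varphi_i^*\leq\ord\deg\varphi_i\leq4\ord m_p$. This proves (c).

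\smallskip
Combining (b) and (c) with $N\ll m_p^3b_p$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $P$ be a large constant. We enlarge $S$ so that it contains the primes up to $P$ and those below $\cS_0$. Let $\cS$ consist of the archimedean places and the places above $S$.

Let $C\in\cC(A,S)$. The group $\Hom(A_{\overline K},\Jac(C))$ is infinite cyclic. A generator pulls back the principal polarization to a multiple of $\theta$. By the symplectic elementary divisor theorem, there are integers $b\mid m$ and a point $y\in Y(K)$ above $A$ such that
\[\Jac(C)\in T_{m,b}(y),\qquad d(C)=(mb)^2.\]
We call $m$ the level of $C$. The Galois image contains $\widehat\Gamma(M)$, so every member of $T_{m,b}(y)$ is the Jacobian of a conjugate of $C$. Hence $T_{m,b}(y)$ is good at every place outside $\cS$.

Let $n\mid m$. Summing Lemma \ref{atp} over the places outside $\cS$ that do not divide $m/n$, we get
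\[\sum_{v\notin\cS,\ v\nmid m/n}i_v(y,D_n)\ll n^3\,\frac{\log n}{P}.\]
We choose $P$ so that this sum is at most $c_0\eta(n^2)$. Then
\begin{equation}\label{divisors}
n^2\text{ is exceptional for }\cS\cup\{v:v\mid m/n\}\quad\text{whenever }n\mid m.
\end{equation}

To prove part (1), fix a large integer $r$. Suppose that $m$ has at least $2r2^r$ prime factors, counted with multiplicity. The product of the smallest $r2^r$ of them is at most $\sqrt m$. This product has either $r$ distinct prime factors or a prime factor of multiplicity at least $2^r$. So $m$ has a divisor $m_0\leq\sqrt m$ with at most $r$ distinct prime factors and at least $2^r$ divisors. By \eqref{divisors}, the numbers $(m/a)^2$ with $a\mid m_0$ are exceptional for $\cS\cup\{v:v\mid m_0\}$. They lie in $[m,m^2]$. If $m$ is large in terms of $r$ and $|\cS|$, Theorem \ref{exceptional} gives
\[2^r\ll\bigl(|\cS|+[K:\bQ]\,r\bigr)^7.\]
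This is false for large $r$. So the number of prime factors of $m$ is bounded. The same holds for $d(C)$, which divides $m^4$.

If some isogeny $A\to\Jac(C)$ has degree supported on $\Sigma$, then so does the minimal one, and $d(C)$ is bounded. By Torelli's theorem, only finitely many curves have a given $d(C)$. This completes part (1).

For part (2), take $n=m$ in \eqref{divisors}. Then $m^2$ is exceptional for $\cS$. By Theorem \ref{exceptional}, the curves with $d(C)\leq X$ have $O_S(\log^*X)$ possible levels. By part (1), each level has boundedly many divisors $b$. There are at most $|G|$ choices of $y$. Finally, the triple $(m,b,y)$ determines the Galois orbit of $C$. \qed

\begin{rem}\label{remains}
The proof shows that a curve of large level $m$ yields a place $w\in\cS$ and a vector $\lambda\in\Lambda_w(m^2)$ with $s(\lambda)\gg_S\eta(|\lambda|^2)$. So $\cC(A,S)$ would be finite if Proposition \ref{lattice}(2) could be improved to $s(\lambda)=o(\eta(|\lambda|^2))$ at each fixed place. At an archimedean place, this asks for a lower bound for linear forms in $1,\tau_1,\tau_2,\tau_3$ and $\tau_2^2-\tau_1\tau_3$. After clearing denominators these forms are quadratic in the periods of $A$, so the theory of linear forms in abelian logarithms does not apply directly. We do not know how to prove such a bound.
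\end{rem}

\begin{thebibliography}{SSTT}

\bibitem[BIR]{BIR} M.~Baker, S.~Ih and R.~Rumely, \emph{A finiteness property of torsion points}, Algebra Number Theory \textbf{2} (2008).

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem[BG]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[Cha]{Ch} F.~Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018).

\bibitem[Che]{Cheng} Q.~Cheng, \emph{Small sums of roots of unity: polylogarithmic exceptional sets and conditional separation}, arXiv:2610.27231.

\bibitem[Co]{Co} P.~Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. \textbf{95} (1984).

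\bibitem[Di]{Dim} V.~Dimitrov, \emph{Convergence to the Mahler measure and the distribution of periodic points for algebraic $\bZ^d$-actions}, preprint, 2016.

\bibitem[Fal]{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Far]{Far} L.~Fargues, \emph{La filtration canonique des points de torsion des groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[vdG1]{vdG1} G.~van der Geer, \emph{On the geometry of a Siegel modular threefold}, Math. Ann. \textbf{260} (1982).

\bibitem[vdG2]{vdG2} G.~van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem[GI]{GI} D.~Grant and S.~Ih, \emph{Integral division points on curves}, Compos. Math. \textbf{149} (2013).

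\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, \emph{On singular moduli}, J. Reine Angew. Math. \textbf{355} (1985).

\bibitem[Ha]{Hab} P.~Habegger, \emph{Singular moduli that are algebraic units}, Algebra Number Theory \textbf{9} (2015).

\bibitem[HP]{HP} P.~Habegger and F.~Pazuki, \emph{Bad reduction of genus $2$ curves with CM jacobian varieties}, Compos. Math. \textbf{153} (2017).

\bibitem[HMR]{HMR} S.~Herrero, R.~Menares and J.~Rivera-Letelier, \emph{There are at most finitely many singular moduli that are $S$-units}, Compos. Math. \textbf{160} (2024).

\bibitem[Ig]{Ig} J.~Igusa, \emph{On the ring of modular forms of degree two over $\bZ$}, Amer. J. Math. \textbf{101} (1979).

\bibitem[Ka]{Ka} E.~Kani, \emph{Elliptic curves on abelian surfaces}, Manuscripta Math. \textbf{84} (1994).

\bibitem[La]{La} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem[Me]{Me} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

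\bibitem[Oo]{Oo} F.~Oort, \emph{Finite group schemes, local moduli for abelian varieties, and lifting problems}, Compositio Math. \textbf{23} (1971).

\bibitem[Sc]{Sch} S.~Schmid, \emph{Integrality properties in the moduli space of elliptic curves: isogeny case}, Q. J. Math. \textbf{73} (2022).

\bibitem[Se]{Se} J.-P.~Serre, \emph{R\'esum\'e des cours de 1985--1986} and \emph{Lettre \`a Marie-France Vign\'eras}, in: \OE uvres IV, Springer, 2000.

\bibitem[SSTT]{SSTT} A.~N.~Shankar, A.~Shankar, Y.~Tang and S.~Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi \textbf{10} (2022).

\bibitem[ST]{ST} A.~N.~Shankar and Y.~Tang, \emph{Exceptional splitting of reductions of abelian surfaces}, Duke Math. J. \textbf{169} (2020).

\bibitem[Ta]{Tay} S.~Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, Algebra Number Theory \textbf{19} (2025).

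\end{thebibliography}

\end{document}
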